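\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\adj}{adj}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Small roots and linear sets]{Small roots of characteristic polynomials and linear sets over finite subfields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe, over an arbitrary field, the line arrangements whose characteristic polynomial has a small root. If $n$ lines have a root $a$ with $n\ge 40a$, then all but $2a$ of them are concurrent, or are defined by the elements of a vector space over a finite subfield. The size of this space is optimal up to a constant factor. The result extends to hyperplane arrangements. It gives an inverse form of Beck's theorem in every characteristic: a point set spanning few lines lies mostly on a line or in a small linear set. The proof identifies the vector fields of degree $k$ with at least $40k$ invariant lines.
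\end{abstract}

\maketitle

\section{Main results}

Throughout, $\K$ is an arbitrary field, $p\ge0$ is its characteristic and $V=\K^3$. A \textbf{line arrangement} is a finite set $\A$ of lines in $\PP(V)$. We identify a line with a plane $H=\ker\alpha\subset V$. Let $n=|\A|$, and let $m_z$ be the number of lines through a point $z$. The reduced characteristic polynomial is
$$
\chi_0(\A,t)=t^2-(n-1)t+\sum_z(m_z-1)-(n-1),
$$
where $z$ runs over the \textbf{multiple points}, those with $m_z\ge2$. It is the characteristic polynomial of the affine arrangement obtained by sending one line to infinity.

Let $\F\subset\K$ be a finite subfield and $\Lambda\subset V^*$ a finite $\F$-subspace. We put
$$
\A(\Lambda)=\{\ker\alpha\mid 0\ne\alpha\in\Lambda\}.
$$
The dual point set is an \textbf{$\F$-linear set} in the sense of finite geometry \cite{Lu}.

Abe \cite{Ab} proved, in every characteristic, that the roots of $\chi_0$ restrict the number of intersection points on each line. We show that a small root forces a structure on the whole arrangement.

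\begin{theorem}\label{main}
Suppose that $\chi_0(\A,t)=(t-a)(t-a')$ with real numbers $a\le a'$, and that $n\ge40a$. Then one of the following holds.
\begin{enumerate}
\item All but at most $a$ lines of $\A$ pass through one point.
\item There are a finite subfield $\F\subset\K$, of order $s$, and an $\F$-subspace $\Lambda\subset V^*$ with $|\Lambda|\le\frac32s^2a$, such that all but at most $2a$ lines of $\A$ belong to $\A(\Lambda)$.
\end{enumerate}
\end{theorem}

In particular, the subfields of $\K$ limit the exponents of free arrangements.

\begin{cor}\label{free}
Suppose that every finite subfield of $\K$ has at most $s_0$ elements. Let $\A$ be free with exponents $(1,d_1,d_2)$, $d_1\le d_2$, and suppose that no point lies on more than $d_2$ lines. Then $d_2<\max\{39,\frac32s_0+4\}\,d_1$.
\end{cor}

\begin{rem}
(1) In characteristic zero, Theorem \ref{main} follows, with a better constant, from known bounds on invariant lines \cite{AGL,Pe} and on degrees of logarithmic derivations \cite{dPW}. The new assertion is the structure in alternative (2).

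(2) The closest earlier results concern blocking sets. An arrangement over a finite field has $|\K|$ as a root exactly when it is dual to a blocking set. Such arrangements are free (\cite{Y}, \cite[\S6]{Ab}). Sziklai's linearity conjecture \cite{S1} says that the minimal ones whose other root is at most $|\K|/2$ have the form $\A(\Lambda)$. The case of graphs of functions was studied in \cite{BBBSS,Ba}, and a proof of the conjecture is given in the recent preprint \cite{S2}. For blocking sets that statement is sharper than ours, and we claim nothing new there. In Theorem \ref{main} the field is arbitrary, and $\A$ need not be free or have any covering property. Our proof does not use \cite{S2}, and we have not compared the two methods.

(3) The constant $40$ is not optimized. It cannot be replaced by $3$, by Example \ref{ex} (4). We do not settle the range in between. Nor do we settle Terao's conjecture, which was recently shown to fail over $\F_{121}$ \cite{Ts}.
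\end{rem}

\begin{example}\label{ex}
(1) For $\Lambda=\F^3$ we have $\chi_0=(t-s)(t-s^2)$, so $|\Lambda|=s^2a$.

(2) Let $U\subset\K$ be a nonzero $\F$-subspace with $u$ elements, and $\Lambda=\F\times\F\times U$. Then $\chi_0=(t-u)(t-su)$, and again $|\Lambda|=s^2a$.

(3) Let $\Lambda$ have a basis of $r\ge4$ vectors with algebraically independent coordinates. Every multiple point of $\A(\Lambda)$ has multiplicity $s+1$, so $a$ is about $n/s$ for large $s$. This arrangement lies in no finite subplane. Thus subplanes alone would not suffice in Theorem \ref{main}.

(4) The complex arrangement $xyz(x^d-y^d)(y^d-z^d)(z^d-x^d)=0$ has $a=d+1$ and $n=3a$. Neither alternative holds for it.
\end{example}

Theorem \ref{main} comes from a result on derivations. We view a derivation $\theta$ of degree $k$ as a vector of three forms of degree $k$ in $x\in V$. It is \textbf{reduced} if the entries of the cross product $x\times\theta$ have greatest common divisor $1$. A line $H=\ker\alpha$ is \textbf{invariant} if $\alpha\cdot\theta$ vanishes on $H$. If $u_1,\dots,u_r$ is an $\F$-basis of $\Lambda$ and $s=|\F|$, define a covector $\omega_\Lambda(x)$ by the Moore-type determinant
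$$
\omega_\Lambda(x)\cdot v=\det\bigl(u_i(v),\,u_i(x),\,u_i(x)^s,\,\dots,\,u_i(x)^{s^{r-2}}\bigr)_{1\le i\le r}.
$$

\begin{theorem}\label{der}
Let $\theta$ be a reduced derivation of degree $k\ge1$, and let $\A$ consist of at least $40k$ invariant lines. Then there are a finite subfield $\F\subset\K$, of order $s$, and an $\F$-subspace $\Lambda\subset V^*$ such that
\begin{enumerate}
\item $|\Lambda|\le\frac32s^2k$;
\item all but at most $2k$ lines of $\A$ belong to $\A(\Lambda)$;
\item $x\times\theta$ is $\omega_\Lambda$ divided by a greatest common divisor of its entries.
\end{enumerate}
\end{theorem}

The proof has three parts. First we show that a multiple of $\theta$ is multilinear in several Frobenius powers of $x$. Next we show that this multilinear map is a determinant on an auxiliary vector space $Y$. Finally, $\Lambda$ is recovered as the set of covectors whose Frobenius powers form an element of $Y$.

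The structure theorem holds in all dimensions. For a central arrangement $\A$ in $\K^\ell$, let $b_2(\A)=\sum_X(m_X-1)$. Here $X$ runs over the intersections of codimension two, and $m_X$ is the number of hyperplanes containing $X$. We define $\A(\Lambda)$ as before.

\begin{theorem}\label{high}
Let $\A$ consist of $n$ hyperplanes in $\K^\ell$, and put $\beta=b_2(\A)/n$. If $n\ge42\beta$, then all but at most $3\beta$ of them contain a common subspace of codimension two, or all but at most $3\beta$ of them belong to $\A(\Lambda)$. In the second case $\Lambda\subset(\K^\ell)^*$ is a vector space over a finite subfield of order $s$, and $|\Lambda|\le2s^2\beta$.

Conversely, if all but $j$ hyperplanes of $\A$ belong to some $\A(\Lambda)$, then $\beta\le j+2|\Lambda|/s^2$.
\end{theorem}

Beck's theorem \cite{Be} says that $n$ points of the real plane span at least a constant times $n^2$ lines, unless most of them are collinear. It fails in positive characteristic. Weaker bounds over prime fields go back to \cite{BKT}, and dimension bounds for Sylvester--Gallai configurations over finite fields are proved in \cite{BDSS}. The following corollary says that linear sets account for every failure.

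\begin{cor}\label{beck}
Let $P$ be a set of $n\ge2$ points in a projective space over $\K$.
\begin{enumerate}
\item Suppose that $P$ spans $L$ lines and $n\ge42\sqrt L$. Then all but at most $3\sqrt L$ points of $P$ lie on one line, or lie in a linear set with $|\Lambda|\le2s^2\sqrt L$.
\item Suppose that $P$ is not collinear and that every line it spans contains at least $m\ge42$ of its points. Then all but at most $3n/m$ points of $P$ lie in a linear set with $|\Lambda|\le2s^2n/m$.
\end{enumerate}
\end{cor}

Section 2 collects the tools. Section 3 constructs the multilinear map and the space $Y$. Section 4 proves Theorems \ref{der} and \ref{main} and Corollary \ref{free}. Section 5 treats higher dimensions.

\section{Preliminaries}

We refer to \cite{OT} for arrangements. Zero sets and general points are taken over an algebraic closure of $\K$. A vector or matrix of polynomials is \textbf{primitive} if its entries have greatest common divisor $1$. A polynomial vector proportional to a primitive one is a polynomial multiple of it.

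If $q$ is a power of $p$, then $x^q$ denotes the coordinatewise power. For $H=\ker\alpha$ we put $H^q=\ker\alpha^q$.

Hasse derivatives are defined by $P(x+v)=\sum_ID^IP(x)v^I$, and $D_v^{(i)}P$ is the part of degree $i$ in $v$. When $p>0$, let
$$
b=\text{the least power of $p$ with } b\ge7 .
$$
Then $b/p\le5$. Therefore a rational function killed by all $D^I$ with $1\le|I|\le5$ is a rational function of $x^b$. When $p=0$ it is constant.

In the next three lemmas $p>0$.

\begin{lemma}[Polarization]\label{pol}
Let $q_0<\dots<q_h$ be powers of $p$. Let $P(x_0,\dots,x_h)$ be a polynomial in vector variables, of degree less than $q_{i+1}/q_i$ in $x_i$ for all $i<h$. If $P(x^{q_0},\dots,x^{q_h})$ is zero, then $P=0$. If it vanishes for $x\in H$, then $P$ vanishes on $H^{q_0}\times\dots\times H^{q_h}$.
\end{lemma}

\begin{proof}
The substitution sends distinct monomials to distinct monomials, by uniqueness of mixed-radix expansions. For the second claim, use as coordinates a basis of $H$ and its $q_i$-th powers.
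\end{proof}

Three distinct lines through a point $z$ can be defined by forms $\alpha_1,\alpha_2,\alpha_1+\alpha_2$. Here $\alpha_1$ may be prescribed, and it determines $\alpha_2$.

\begin{lemma}\label{three}
Let $q$ be a power of $p$, and let $L:z^\perp\to V^*$ be linear. Suppose that $L(\alpha)\in\K\alpha^q$ for $\alpha=\alpha_1,\alpha_2,\alpha_1+\alpha_2$. Then there is $c\in\K$ such that
$$
L(\gamma_1\alpha_1+\gamma_2\alpha_2)=c(\gamma_1\alpha_1^q+\gamma_2\alpha_2^q)\qquad(\gamma_1,\gamma_2\in\K).
$$
In particular $L$ is zero or injective. If it is injective and $\alpha=\alpha_1+\gamma\alpha_2$, then $L(\alpha)\in\K\alpha^q$ if and only if $\gamma^q=\gamma$.
\end{lemma}

\begin{proof}
Compare coefficients in $L(\alpha_1+\alpha_2)\in\K(\alpha_1^q+\alpha_2^q)$.
\end{proof}

The next lemma is a version of the classical fact that a local map taking lines to lines is projective.

\begin{lemma}\label{mob}
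Let $E$ be a field of characteristic $p$, and let $\Phi\in E[w_1,w_2,w_3]^3$ be homogeneous. Assume that
\begin{enumerate}
\item[(a)] $\det(\Phi,\partial_i\Phi,\partial_j\Phi)\ne0$ for some $i,j$;
\item[(b)] $\det(\Phi,D_v^{(1)}\Phi,D_v^{(i)}\Phi)=0$ identically in $v$, for $2\le i\le7$.
\end{enumerate}
Then $\Phi$ is proportional to $Mw$, where $\det M\ne0$ and the entries of $M$ are forms of equal degree in $E[w^b]$.
\end{lemma}

By the Leibniz rule, (a) and (b) together are preserved when $\Phi$ is multiplied by a nonzero rational function.

\begin{proof}
In affine coordinates $u=(u_1,u_2)$, replace $\Phi$ by $(1,f(u))$. The Jacobian matrix $J$ of $f$ is invertible by (a). Let $\m=(v_1,v_2)\subset E(u)[[v]]$. By (b),
$$
f(u+v)\equiv f+\mu(v)Jv\pmod{\m^8}
$$
for a polynomial $\mu$ in $v$ with constant term $1$. Let $\mu_1$ be its linear part. Polarizing the quadratic term gives $(\partial_iJ)v=\mu_1(e_i)Jv+\mu_1(v)Je_i$.

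The derivatives of $f(u+v)$ in $v_i$ and in $u_i$ agree. Compare them modulo $\m^7$, apply $J^{-1}$, and take the determinant with $v$. This gives $\mu\equiv1+\mu_1\mu\pmod{\m^7}$. Hence
\begin{equation}\label{osc}
f(u+v)\equiv f+\frac{Jv}{1-\mu_1(v)}\pmod{\m^8}.
\end{equation}

Let $M(u)$ be the matrix of the projective transformation
$$
u'\longmapsto f+\frac{J(u'-u)}{1-\mu_1(u'-u)}.
$$
Its entries are universal polynomials in $u$, in $1/\det J$, and in the Hasse derivatives of $f$ of order at most two. When $f$ is itself a projective transformation, these polynomials return its matrix up to a scalar. Now substitute $u+v$ for $u$. By \eqref{osc}, the derivatives of order at most two agree modulo $\m^6$ with those of the transformation $M(u)$. So $M(u+v)$ is proportional to $M(u)$ modulo $\m^6$.

The ratios of the entries of $M$ are therefore killed by all $D^I$ with $1\le|I|\le5$, and lie in $E(u^b)$. Since $M\cdot(1,u)=(1,f)$, it remains to homogenize.
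\end{proof}

The following is due to du Plessis and Wall \cite{dPW} in characteristic zero. We recall the standard Riemann--Roch argument (cf.\ \cite{Sch}), which works over any field. Let $D(\A)$ be the module of derivations leaving every line of $\A$ invariant. It contains the Euler derivation $x$.

\begin{prop}\label{small}
Suppose that $n\ge3$ and that $\chi_0(\A,t)$ has real roots $a,a'$ with $a'-a>1$. Then $D(\A)$ contains a derivation of degree at most $a$ which is not a multiple of $x$.
\end{prop}

\begin{proof}
Let $S=\K[x]$. The module $D(\A)/Sx$ is a direct summand of $D(\A)$, so it is reflexive and defines a rank two bundle $\mathcal E$ on $\PP^2$. The module $D(\A)$ is the kernel of $S^3\to\bigoplus_HS/(\alpha_H)$. The cokernel sheaf is supported at the multiple points. Its length at $z$ is $\binom{m_z-1}2$, because $m$ concurrent lines have exponents $(1,m-1)$. Hence
$$
\chi(\mathcal E(d))=(d+1)(d+3-n)+\binom{n-1}2-aa'.
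$$
By Riemann--Roch, $c_1(\mathcal E)=1-n$ and $c_2(\mathcal E)=aa'$.

For $d=\lfloor(n-3)/2\rfloor$ we get $\chi(\mathcal E(d))\ge((a'-a)^2-1)/4>0$. Serre duality gives $h^2(\mathcal E(d))=h^0(\mathcal E(n-4-d))\le h^0(\mathcal E(d))$. So the least $r$ with $h^0(\mathcal E(r))\ne0$ satisfies $r\le d<a'$. A nonzero section of $\mathcal E(r)$ has finitely many zeros, so $(r-a)(r-a')=c_2(\mathcal E(r))\ge0$. Thus $r\le a$.
\end{proof}

\section{The multilinear form of a derivation}

In this section $\theta$ and $\A$ are as in Theorem \ref{der}. Put $N=|\A|\ge40k$ and $\omega=x\times\theta$. On a line $H=\ker\alpha$ of $\A$, the covector $\omega$ is $\alpha$ times a nonzero form of degree $k+1$. It vanishes at the multiple points. Therefore
\begin{equation}\label{count}
\text{$H$ has at most $k+1$ multiple points, and }\sum_{z\in H}(m_z-1)=N-1.
\end{equation}
For each multiple point $z$, the form $z\cdot\omega=\det(z,x,\theta)$ vanishes on all lines of $\A$ through $z$. So it has order at least $m_z$ at $z$.

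For blocking sets, the next lemma corresponds to Sz\H{o}nyi's $1$ modulo $p$ theorem \cite{Sz}.

\begin{lemma}\label{frob}
We have $p>0$. After adding a multiple of $x$ to $\theta$, we have $\theta=F(x^q)$, where $q\ge b$ is a power of $p$ and $F(y)$ is primitive and not a polynomial in $y^p$.
\end{lemma}

\begin{proof}
For $|I|,|J|\le6$, the form $\det(\omega,D^I\omega,D^J\omega)$ has order at least $m_z-6$ at each multiple point $z$. By \eqref{count} it has at least $N-1-5(k+1)>3k+3$ zeros on each $H\in\A$, counted with multiplicity. Its degree is at most $3k+3<N$. So it vanishes on each $H$, and hence identically.

Differentiating $\omega\cdot x=0$ gives $\partial_i\omega\cdot x=-\omega_i$. Hence the $D^I\omega$ with $|I|\le6$ span a plane over $\K(x)$. This plane is already spanned by those with $|I|\le1$, and it is not annihilated by $x$. Let $f$ be a vector annihilating it, normalized to have one entry equal to $1$.

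Let $1\le|J|\le5$, and apply $D^J$ to $f\cdot D^I\omega=0$ for $|I|\le1$. By induction on $|J|$ we get $D^Jf\cdot D^I\omega=0$. So $D^Jf$ is proportional to $f$, and vanishes by the normalization.

If $p=0$, then $f$ is constant and $\omega$ is proportional to $x\times f$, contrary to $k\ge1$. So $p>0$, and $f$ is proportional to $F(x^b)$ for a primitive homogeneous $F$. Then $x\times F(x^b)=g\omega$ for a form $g$. Differentiating, the skew matrix of $v\mapsto v\times F(x^b)$ equals $g\,d\omega+\omega\otimes dg$. At a zero of $g$ it has rank at most one, so it vanishes. As $F$ is primitive, $g$ is constant, and we may take $g=1$. Thus $\theta-F(x^b)$ is a multiple of $x$. Finally, take $q$ maximal.
\end{proof}

From now on $\theta=F(x^q)$ and $\kappa=\deg F=k/q$. In particular $k\ge q\ge7$, and $F$ maps $H^q$ into $H$ for all $H\in\A$. Put $W_v=F\times D^{(1)}_vF$. Call $H$ \textbf{separable} if $W_v$ does not vanish identically on $H^q$ for some $v\in H^q$.

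\begin{lemma}\label{points}
\begin{enumerate}
\item At most $2k$ lines of $\A$ are not separable.
\item If $H$ is separable and $Z$ is a set of multiple points on $H$, then $\sum_{z\in Z}(m_z-1)\le q|Z|+2k$.
\item A form of degree at most $5\kappa$ which vanishes at $z^q$ whenever $m_z\ge9$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\theta'$ be obtained by raising the coefficients of $\theta$ to the $q$-th power. It is reduced and leaves each $H^q$ invariant. If $H$ is not separable, then $W_{\theta'(y)}(y)$ vanishes on $H^q$. This vector has degree $2\kappa-1+k\le2k$, so it suffices to show that it is nonzero.

Suppose it is zero. Each entry of $W_v$ is a covector in $v$ which annihilates $y$ and $\theta'(y)$. So it is a multiple of $y\times\theta'(y)$, which has degree $k+1>2\kappa-1$. Hence $W_v=0$ for all $v$. As $F$ is primitive, its partial derivatives vanish, contrary to Lemma \ref{frob}.

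(2) Choose coordinates with $z=(0,0,1)$, and let $\mu_z$ be the smaller of the orders of $F_1$ and $F_2$ at $z^q$. The form $z\cdot\omega=x_1F_2(x^q)-x_2F_1(x^q)$ has order exactly $q\mu_z+1$ at $z$, so $m_z-1\le q\mu_z$. Each $W_v$ has degree $2\kappa-1$ and order at least $\mu_z-1$ at $z^q$. Hence $\sum_{z\in Z}(\mu_z-1)\le2\kappa$, and (2) follows.

(3) Let $H$ be separable and $Z=\{z\in H\mid m_z\ge9\}$. By \eqref{count} and (2), $N-1\le7(k+1)+q|Z|+2k$. So $|Z|>5\kappa$, and the form vanishes on $H^q$. There are more than $5\kappa$ separable lines.
\end{proof}

\begin{prop}\label{multi}
There are powers $q=q_1<\dots<q_h$ of $p$, with $q_{i+1}\ge bq_i$ and $q_h\le\frac32k$, and a primitive multilinear map $\Theta:V^h\to V$, such that:
\begin{enumerate}
\item $\Theta(x^{q_1},\dots,x^{q_h})$ is a nonzero multiple of $\theta$;
\item for each $i$, the matrix $A_i$ of the map $x_i\mapsto\Theta(x_1,\dots,x_h)$ has nonzero determinant.
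\end{enumerate}
\end{prop}

\begin{proof}
A \emph{stage} consists of powers $q_1<\dots<q_j<Q$ of $p$ and a primitive vector $\Theta_j(x_1,\dots,x_j;w)$. The first power is $q$, and each is at least $b$ times the preceding one. The vector is homogeneous in $w$ and linear in each $x_i$, with a matrix of nonzero determinant. Finally, $\Theta_j(x^{q_1},\dots,x^{q_j};x^Q)$ is a nonzero multiple of $\theta$.

We start with $j=0$, $Q=q$ and $\Theta_0=F$. If $\Theta_j$ does not involve $w$, we stop. If it is a polynomial in $w^p$, we replace $w^p$ by $w$ and $Q$ by $pQ$; this does not happen for $j=0$. Otherwise we show that $Q\le\frac32k$, and construct a stage with $q_{j+1}=Q$ and smaller degree in $w$. This will prove the proposition.

\smallskip
\textbf{Step 1: a degree bound.} Put $\nu=Q/q$. Let $\Phi(y;w)$ be
$$
\Theta_j(y^{q_1/q},\dots,y^{q_j/q};w)
$$
divided by the greatest common divisor of its entries, and let $(c,d)$ be its bidegree. Then $c\le\nu/(b-1)\le\nu/6$, and $\Phi(y;y^\nu)=G(y)F(y)$ for a nonzero form $G$.

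The zero set $B\subset\PP^2\times\PP^2$ of $\Phi$ has dimension at most two, and does not contain the graph $\Gamma=\{(y,y^\nu)\}$. A point off $\Gamma$ lies in $R\times R^\nu$ for exactly one line $R$. So for a general line $R$, the set $B\cap(R\times R^\nu)$ is finite. Two general linear combinations of the entries of $\Phi$ then meet on $R\times R^\nu\cong\PP^1\times\PP^1$ in a scheme of length $2cd$. On the curve $\Gamma\cap(R\times R^\nu)\cong R$ both are divisible by $G$. Hence $\deg G\le2cd\le\nu d/3$. Since $c+\nu d=\kappa+\deg G$, we obtain
\begin{equation}\label{bezout}
c+\nu d\le\tfrac32\kappa.
\end{equation}

\smallskip
\textbf{Step 2: the hypotheses of Lemma \ref{mob}.} All derivatives are now taken in $w$. By Lemma \ref{pol}, $\Phi$ maps $H^q\times H^Q$ into $H$ for each $H\in\A$.

Let $m_z\ge9$ and $2\le i\le7$. At $(y,w)=(z^q,z^Q)$, the determinant
$$
\det(\Phi,D_v^{(1)}\Phi,D_v^{(i)}\Phi)
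$$
is a form of degree at most $8$ in $v$. It vanishes on $H^Q$ for every $H\in\A$ through $z$, since all three columns then lie in $H$. So it is zero. After the substitution $w=y^\nu$, its coefficients are forms in $y$ of degree at most $5\kappa$, by \eqref{bezout}. They vanish by Lemma \ref{points} (3). As $3c<\nu$, Lemma \ref{pol} gives condition (b) for $\Phi$.

Suppose that (a) fails for $\Phi$, and let $m_z\ge9$. The vector $\Phi(z^q;z^Q)$ lies in $\K z$. Suppose it is nonzero. The transpose of the Jacobian matrix of $\Phi$ at $(z^q,z^Q)$ satisfies the hypothesis of Lemma \ref{three}, with the power $Q$. It is not injective on $z^\perp$, because (a) fails. So it is zero there. In either case $\Phi\times\partial_i\Phi$ vanishes at $(z^q,z^Q)$ for all $i$.

As before, $\Phi\times\partial_i\Phi=0$ identically. By Lemma \ref{pol}, $\Theta_j\times\partial_i\Theta_j=0$. Since $\Theta_j$ is primitive, all $\partial_i\Theta_j$ vanish, contrary to our assumption.

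So $\Phi$ satisfies (a) and (b). In particular $d\ge1$, and \eqref{bezout} gives $Q\le\frac32k$. The determinants in (b) have degree $3<b$ in each $x_i$. So Lemma \ref{pol} shows that $\Theta_j$ also satisfies (a) and (b), over $E=\K(x_1,\dots,x_j)$.

\smallskip
\textbf{Step 3: the next stage.} Lemma \ref{mob} gives a primitive matrix $M$ over $\K[x_1,\dots,x_j,w^b]$, homogeneous in $w$, with $\det M\ne0$ and $Mw=g\Theta_j$ for a polynomial $g$. Differentiation gives
$$
M=g\,d\Theta_j+\Theta_j\otimes dg .
$$
As $M$ is primitive, $g$ and its partial derivatives have no common factor. So $g$ has no factor independent of $w$, and is squarefree over $\overline E$.

All $2\times2$ minors of $M$ are divisible by $g$. They are $b$-th powers over $\overline E$, so they are divisible by $g^b$. Now $(\det M)^2=\det\adj M$, and $\det M$ is also a $b$-th power. Therefore $g^{2b}$ divides $\det M$.

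If $g$ has degree $e$ in $x_i$, then $M$ has degree $e+1$ in $x_i$, so $2be\le3(e+1)$ and $e=0$. Thus $g$ depends only on $w$, and $M$ is linear in each $x_i$. Write $M=M'(x_1,\dots,x_j;w^b)$, where $M'$ has degree $d'$ in its last variable. Then $2\deg g\le3d'$ and $bd'+1=\deg_w\Theta_j+\deg g$. Hence $d'<\deg_w\Theta_j$.

Put $\Theta_{j+1}=M'(x_1,\dots,x_j;w)\,x_{j+1}$ and $q_{j+1}=Q$, and replace $Q$ by $bQ$. The vector $\Theta_{j+1}$ is primitive, because $M'$ is primitive and $\det M'\ne0$. It specializes to $g\Theta_j$, so the other requirements for a stage hold.
\end{proof}

Put $q_0=1$ and $k'=q_1+\dots+q_h$, so that $k'\le\frac74k$. Write $\x=(x_0,\dots,x_h)$ and $\widehat H=H^{q_0}\times\dots\times H^{q_h}$. By Lemma \ref{pol}, $\Theta$ maps $H^{q_1}\times\dots\times H^{q_h}$ into $H$ for each $H\in\A$. Since $6(k'+1)<38k$, the same lemma gives:
\begin{equation}\label{vanish}
\parbox{0.8\textwidth}{A multihomogeneous polynomial of degree at most $6$ in each $x_i$, which vanishes on $\widehat H$ for at least $38k$ lines $H$, is zero.}
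\end{equation}

\begin{prop}\label{det}
There are a subspace $Y\subset(V^*)^{h+1}$ of dimension $h+2$ and a multilinear map $\xi=(\xi_0,\dots,\xi_h):V^{h+1}\to Y$, with all $\xi_i\ne0$, having the following properties.
\begin{enumerate}
\item We have $\xi_0=x_0\times\Theta$, and $\xi$ vanishes when $x_0=\Theta$. For $i\ge1$ we have ${}^tA_i\xi_0=\Delta_i\xi_i$, where $\Delta_i$ divides the entries of $\adj A_i$.
\item The vector $\xi(\x)$ solves the equations $\lambda_i\cdot x_i=0$ $(0\le i\le h)$ in $\lambda\in Y$. It is nonzero if and only if these equations are linearly independent.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\theta_0=\Theta$, $\Delta_0=1$ and $\xi_0=x_0\times\Theta$. For $i\ge1$, put $\theta_i=\adj(A_i)x_0$, and let $\Delta_i$ be the greatest common divisor of the entries of $\adj A_i$. Then $\theta_i$ does not involve $x_i$, and ${}^tA_i\xi_0=\theta_i\times x_i$. Define $\xi_i=(\theta_i/\Delta_i)\times x_i$. Each $\xi_i$ is primitive.

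\smallskip
\textbf{Step 1: $\xi$ is multilinear.} Fix distinct $i,j\ge1$, and let $A_i'$ be $A_i$ with $\theta_j$ substituted for $x_j$. Let $H=\ker\alpha\in\A$. On $\widehat H$ we have $\xi_0\in\K\alpha$ and $\theta_j\in H^{q_j}$, and both $A_i$ and $A_i'$ map $H^{q_i}$ into $H$. So ${}^tA_i\xi_0$ and ${}^tA_i'\xi_0$ both lie in $\K\alpha^{q_i}$. Their cross product has degree at most $6$ in each variable. By \eqref{vanish},
\begin{equation}\label{parallel}
{}^tA_i'\xi_0\ \text{ is a polynomial multiple of }\xi_i .
\end{equation}

The vector $\theta_j$ is general when $x_0$ is, so $\det A_i'\ne0$. Hence ${}^tA'_i\xi_0$ is nonzero, and it has degree one in $x_j$. So $\xi_i$ has degree at most one in $x_j$. If this degree were zero, then $A_i$ would be independent of $x_j$ up to a scalar, and $A_j$ would have rank one. Thus $\xi$ is multilinear.

\smallskip
\textbf{Step 2: $\xi$ vanishes when $x_j=\theta_j/\Delta_j$.} Let $i,j\ge1$ be distinct. Replacing $x_j$ by $x_j+\varepsilon\theta_j$ leaves $\xi_0$ unchanged and adds $\varepsilon\,{}^tA_i'\xi_0$ to $\Delta_i\xi_i$. By \eqref{parallel}, $\xi_i|_{x_j=\theta_j}$ is a polynomial multiple of $\xi_i$. It does not involve $x_j$, so it is zero.

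The case $i=j$ is clear. The case $i=0$ follows from $A_j\theta_j=(\det A_j)x_0$. The case $j=0$ follows from $\Delta_i\xi_i={}^tA_i\xi_0$.

\smallskip
\textbf{Step 3: the image of $\xi$.} We work over $\overline\K$. Let $\lambda=\xi(\x)$ have all components nonzero. Then $\ker\lambda_j$ is spanned by $x_j$ and the value of $\theta_j/\Delta_j$. By Step 2, replacing $x_j$ by a general vector of $\ker\lambda_j$ multiplies $\xi$ by a nonzero scalar. Doing this for $j=0,\dots,h$ in turn, we get
\begin{equation}\label{fibre}
\xi(\ker\lambda_0\times\dots\times\ker\lambda_h)=\overline\K\lambda .
\end{equation}
Let $Y$ be the closure of the image of $\xi$. It is an irreducible cone, and $\dim\PP(Y)\le h+1$ by \eqref{fibre}.

For general $x_1,\dots,x_h$, the space $\xi(V,x_1,\dots,x_h)$ is a line in $\PP(Y)$. Each projection to $V^*$ is injective on it, because $\det A_j\ne0$. So two distinct points $\lambda,\lambda'$ of this line determine each $x_j$ up to a scalar, as $\ker\lambda_j\cap\ker\lambda_j'$. Such pairs therefore form a family of dimension $2h+2$ in $\PP(Y)\times\PP(Y)$. It follows that this family is dense, that $\dim\PP(Y)=h+1$, and that $\PP(Y)$ contains its general secant line. Hence $Y$ is a linear space. It is spanned by the coefficients of $\xi$, so it is defined over $\K$.

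For general $\x$, the solution space in (2) contains the general point $\xi(\x)$ of $Y$. By \eqref{fibre}, a general element of this solution space is proportional to $\xi(\x)$. So the $h+1$ equations are independent for general $\x$. The vector of their signed maximal minors is then nonzero, multilinear and proportional to $\xi$. As $\xi$ is primitive, it is a constant multiple of $\xi$. This proves (2).
\end{proof}

\section{Proof of Theorems \ref{der} and \ref{main}}

\begin{proof}[Proof of Theorem \ref{der}]
We keep the notation of Section 3. Put
$$
\F=\{c\in\K\mid c^{q_i}=c\text{ for all }i\},\qquad s=|\F|,\qquad
\delta_i(x)=(\det A_i)(x^{q_1},\dots,x^{q_h}).
$$
By Lemma \ref{pol}, $\delta_i$ is a nonzero form in $x^q$, of degree at most $3k'$ in $x$. So it vanishes on at most $3k'/q<k$ lines, and at no more than $3k'/q$ points of any other line.

Choose indices $l_0=1,l_1,\dots,l_e$ so that the fields
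$$
\F_{(j)}=\{c\in\K\mid c^{q_l}=c\text{ for }l=l_0,\dots,l_j\}
$$
decrease strictly and end with $\F_{(e)}=\F$. Then $|\F_{(j)}|\le q/2^j$. Hence $e+1\le\log_2q$, which gives $(e+1)/q\le3/8$.

Put $\delta=\delta_{l_0}\cdots\delta_{l_e}$. Call a multiple point $z$ \emph{good} if $\delta(z)\ne0$, and call a line $H\in\A$ \emph{good} if $\delta$ does not vanish on it. Every line of $\A$ through a good point is good. At most $\frac38\cdot3k'<2k$ lines are not good.

\smallskip
\textbf{Step 1: most lines meet a good line at good points.} Let $\delta_i(z)\ne0$. The matrix ${}^tA_i$, evaluated at $(z^{q_1},\dots,z^{q_h})$, is injective and sends $\alpha$ into $\K\alpha^{q_i}$ for each line $\ker\alpha\in\A$ through $z$. Suppose that $\delta_{l_0},\dots,\delta_{l_j}$ are nonzero at $z$ and $m_z\ge3$. By Lemma \ref{three}, all lines through $z$ are defined by $\F_{(j)}$-combinations of $\alpha_1,\alpha_2$, whenever $\alpha_1,\alpha_2,\alpha_1+\alpha_2$ define three of them. In particular $m_z-1\le|\F_{(j)}|$.

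Let $H$ be good. The vector $\Theta(y^{q_1/q},\dots,y^{q_h/q})$ is a multiple of $F(y)$ and has Jacobian matrix $A_1$. So $H$ is separable. By Lemma \ref{points} (2), at most $3k'+2k$ other lines meet $H$ at zeros of $\delta_1$. For $j\ge1$, consider the points at which $\delta_{l_j}$ is the first factor of $\delta$ to vanish. They carry at most $(3k'/q)|\F_{(j-1)}|\le3k'/2^{j-1}$ other lines. Since $9k'+2k<18k$,
\begin{equation}\label{most}
\text{at least $N-1-18k$ other lines meet $H$ at good points.}
\end{equation}

At a good point $z$, the vector $\Theta(z^{q_1},\dots,z^{q_h})$ is a nonzero multiple of $z$. By Proposition \ref{det} (1), the formula
$$
\lambda_z\bigl(x_0\times\Theta(z^{q_1},\dots,z^{q_h})\bigr)=\xi(x_0,z^{q_1},\dots,z^{q_h})
$$
defines a linear map $\lambda_z:z^\perp\to Y$. The $0$-th component of $\lambda_z(\alpha)$ is $\alpha$. If $z\in H=\ker\alpha$, then $\lambda_z(\alpha)$ is a value of $\xi$ on $\widehat H$.

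\smallskip
\textbf{Step 2: $\xi_i(\widehat H)\subset\K\alpha^{q_i}$ for every good $H=\ker\alpha$ and every $i$.} This is clear for $i=0$. Fix $i\ge1$, and call a line of $\A$ \emph{exceptional} if $\delta_i$ vanishes on it. There are fewer than $k$ exceptional lines. For any other line the claim holds, because $\Delta_i\xi_i={}^tA_i\xi_0$ and $\Delta_i$ does not vanish identically on $\widehat H$.

Now let $H$ be any good line. Let $Z$ be the set of good points on $H$ which lie on at least three non-exceptional lines other than $H$. By \eqref{count} and \eqref{most}, the points of $Z$ carry at least
$$
N-1-18k-2(k+1)-k\ge18k
$$
other lines. Each carries at most $q$ of them, so $|Z|>k'/q$.

For $z\in Z$, apply Lemma \ref{three} to the $i$-th component of $\lambda_z$ and to three non-exceptional lines through $z$. By Step 1, $\alpha$ is proportional to an $\F$-combination of $\alpha_1,\alpha_2$. So the $i$-th component of $\lambda_z(\alpha)$ lies in $\K\alpha^{q_i}$. Thus, for each $x_0\in H$, the vector
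$$
\alpha^{q_i}\times\xi_i(x_0,y^{q_1/q},\dots,y^{q_h/q})
$$
vanishes at more than $k'/q$ points $y$ of $H^q$. Its degree in $y$ is $k'/q$, so it vanishes on $H^q$. Lemma \ref{pol} proves the claim.

Since $\xi$ does not vanish identically on $\widehat H$, Proposition \ref{det} (2) now gives:
\begin{equation}\label{unique}
\parbox{0.8\textwidth}{For good $H=\ker\alpha$, the elements of $Y\cap(\K\alpha^{q_0}\times\dots\times\K\alpha^{q_h})$ form a one-dimensional space. It contains $\xi(\widehat H)$, and is spanned by $\lambda_z(\alpha)$ for any good $z\in H$.}
\end{equation}

\smallskip
\textbf{Step 3: the space $\Lambda$.} Fix a good line $\ker\alpha_*$. By \eqref{unique} there are $\tau_0=1,\tau_1,\dots,\tau_h\in\K$ such that the $\F$-linear map
$$
\iota(\alpha)=(\tau_0\alpha^{q_0},\dots,\tau_h\alpha^{q_h})
$$
sends $\alpha_*$ into $Y$. Define $\Lambda=\{\alpha\in V^*\mid\iota(\alpha)\in Y\}$. It is an $\F$-subspace.

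Suppose that $\alpha_1\in\Lambda$ defines a good line, and that $z$ is a good point on it with $m_z\ge3$. Choose $\alpha_2$ so that $\alpha_1,\alpha_2,\alpha_1+\alpha_2$ define three lines of $\A$ through $z$. By \eqref{unique}, $\lambda_z(\alpha_1)=\iota(\alpha_1)$. By Step 2 and Lemma \ref{three}, applied to each component, $\lambda_z(\alpha_2)=\iota(\alpha_2)$. Hence $\F\alpha_1+\F\alpha_2\subset\Lambda$. By Step 1, all lines of $\A$ through $z$ belong to $\A(\Lambda)$.

Call two lines adjacent if they meet at a good point with $m_z\ge3$. By \eqref{count} and \eqref{most}, every good line is adjacent to at least $N-19k-2>N/2$ lines. So any two good lines have a common neighbour, and every good line belongs to $\A(\Lambda)$. This proves (2).

\smallskip
\textbf{Step 4: the size of $\Lambda$.} If $\tau_i=0$, then $\xi_i$ vanishes on $\widehat H$ for all good $H$, by \eqref{unique}. This contradicts \eqref{vanish}. So all $\tau_i$ are nonzero.

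Take $z,\alpha_1,\alpha_2$ as in Step 3. By Proposition \ref{det} (2), the equations $\lambda_i\cdot z^{q_i}=0$ for $1\le i\le h$ are independent on $Y$. So their solution space is $\lambda_z(z^\perp)$. If $\alpha=\gamma_1\alpha_1+\gamma_2\alpha_2$ lies in $\Lambda$, it follows that $\iota(\alpha)=\lambda_z(\alpha)=\gamma_1\iota(\alpha_1)+\gamma_2\iota(\alpha_2)$. Hence $\gamma_1,\gamma_2\in\F$, and $|\Lambda\cap z^\perp|=s^2$.

On the other hand, $\xi(z^{q_0},\dots,z^{q_h})=0$. So there is a nontrivial relation $\sum_{i=0}^hc_i\,\lambda_i\cdot z^{q_i}=0$ on $Y$. For $\alpha\in\Lambda$, the scalar $\alpha\cdot z$ is then a root of the nonzero polynomial $\sum_ic_i\tau_iT^{q_i}$. Therefore $|\Lambda|\le s^2q_h\le\frac32s^2k$, which is (1).

\smallskip
\textbf{Step 5: the derivation.} Let $\alpha\in\Lambda$ define a good line $H$. By \eqref{unique}, $\Lambda\cap\K\alpha=\F\alpha$. Take an $\F$-basis $u_1=\alpha,u_2,\dots,u_r$ of $\Lambda$. On $H$, the covector $\omega_\Lambda$ is $\alpha$ times the Moore determinant of $u_2,\dots,u_r$. That determinant is a product of nonzero $\F$-combinations of $u_2,\dots,u_r$ \cite{Mo}, so it does not vanish on $H$.

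Thus $\omega_\Lambda\ne0$, and $\omega\times\omega_\Lambda$ vanishes on at least $38k$ lines. Its degree is at most $k+1+2s^{r-2}\le4k+1$, so it is zero. As $\omega$ is primitive, (3) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $n\ge3$. Then $a'-a=n-1-2a>1$. Let $\eta\in D(\A)$ be given by Proposition \ref{small}, of degree $r\le a$. Write $x\times\eta=g\omega$ with $\omega$ primitive. Since $\omega\cdot x=0$, we have $\omega=x\times\theta$ for a reduced derivation $\theta$ of degree $k=r-\deg g$.

Every line of $\A$ on which $g$ does not vanish is invariant under $\theta$. This excludes at most $a-k$ lines. If $k=0$, the invariant lines pass through the point $\theta$, and (1) holds. If $k\ge1$, there are at least $n-a+k\ge40k$ invariant lines in $\A$. Theorem \ref{der} gives (2), with at most $a-k+2k\le2a$ exceptions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{free}]
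By Terao's factorization theorem \cite[Theorem 4.137]{OT}, $a=d_1$ and $n=1+d_1+d_2$. If $n<40d_1$, then $d_2<39d_1$. Otherwise Theorem \ref{main} applies, and alternative (1) is excluded by hypothesis. So
$$
n\le2d_1+\frac{|\Lambda|}{s-1}\le2d_1+\tfrac32(s+2)d_1\le(\tfrac32s_0+5)d_1 .\qedhere
$$
\end{proof}

\section{Higher dimensional version}

\begin{proof}[Proof of Theorem \ref{high}]
For the first claim we may assume $\ell\ge3$ and $n\ge3$. Let $\K'$ be obtained from $\K$ by adjoining the entries of a $3\times\ell$ matrix of indeterminates. This matrix defines an injective $\K$-linear map $\rho:(\K^\ell)^*\to(\K')^3$. It sends any two or three $\K$-independent covectors to $\K'$-independent ones. So $\A$ gives an arrangement $\A'$ of $n$ lines over $\K'$. The multiple points of $\A'$ correspond to the intersections of codimension two of $\A$, with the same multiplicities.

Since $b_2(\A)\le n^2/42$, we have $\chi_0(\A',n/40)<0$. Hence the roots $a\le a'$ are real and $a<n/40$. From $a(n-1-a)=b_2(\A)-n+1$ we get $a\le\frac{40}{39}\beta$. Apply Theorem \ref{main} to $\A'$. Its alternative (1) gives the first case of the claim.

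In alternative (2), the finite field $\F\subset\K'$ lies in $\K$. Let $\Lambda'$ be the space constructed in Section 4, with $\alpha_*$ chosen in the image of $\rho$. In Step 3 there, forms defining all good lines were obtained from $\alpha_*$ by one repeated operation. It passes from $\alpha_1$ to $\F\alpha_1+\F\alpha_2$, where $\alpha_1,\alpha_2,\alpha_1+\alpha_2$ define three concurrent lines. The three corresponding hyperplanes are dependent over $\K$, and $\alpha_1$ determines $\alpha_2$. So if $\alpha_1$ lies in the image of $\rho$, then so does $\alpha_2$. Hence $\Lambda=\rho^{-1}(\Lambda')$ defines all but at most $2a\le3\beta$ hyperplanes of $\A$, and $|\Lambda|\le\frac32s^2a\le2s^2\beta$.

For the converse, order $\A$ so that the members of $\A(\Lambda)$ come first. Then $b_2(\A)$ is the sum, over $H\in\A$, of the number of distinct intersections of $H$ with earlier hyperplanes. For $H=\ker\alpha$ with $\alpha\in\Lambda$, this number is at most the number of one-dimensional subspaces of $\Lambda/\F\alpha$, which is at most $2|\Lambda|/s^2$. For each of the other $j$ hyperplanes it is at most $n$.
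\end{proof}

\begin{proof}[Proof of Corollary \ref{beck}]
Let $\A$ be the arrangement dual to $P$. The lines spanned by $P$ correspond to the intersections $X$ of codimension two, and $\sum_Xm_X(m_X-1)=n(n-1)$.

(1) The Cauchy--Schwarz inequality gives $b_2(\A)\le n\sqrt L$. So $\beta\le\sqrt L$, and Theorem \ref{high} applies.

(2) Here $b_2(\A)\le n(n-1)/m$, so $\beta\le n/m$ and Theorem \ref{high} applies. Suppose that a line contains $n'\ge n-3n/m$ points of $P$, and choose a point of $P$ off it. The lines joining this point to those $n'$ points contain at least $(m-1)n'>n$ points of $P$, which is impossible. So the second case of the theorem holds.
\end{proof}

\end{document}
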